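\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Conj}[Thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\ml}{\mathsf{l}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1}:}

\title{Cosmetic surgery on knots in homology lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gordon's cosmetic surgery conjecture holds for all knots in a closed $3$-manifold whose first homology is finite cyclic and whose fundamental group has residually nilpotent commutator subgroup. These manifolds include almost every Dehn surgery on the figure-eight knot, and on infinitely many other hyperbolic knots.
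\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a compact connected oriented $3$-manifold whose boundary is a torus, and write $\cong$ for orientation-preserving homeomorphism. Fillings along distinct slopes $\alpha,\beta$ are \textit{purely cosmetic} if $M(\alpha)\cong M(\beta)$. Gordon conjectured that, apart from degenerate cases, only a symmetry of $M$ can cause this.

\begin{Conj}[{\cite[\S6]{Gor91}, \cite[Problem~1.81]{Kir97}}]\label{conj:cos}
Suppose $M$ is irreducible and is not a solid torus. If $M(\alpha)\cong M(\beta)$, then an orientation-preserving homeomorphism of $M$ takes $\alpha$ to $\beta$.
\end{Conj}

We say that the conjecture \textit{holds for $Y$} if it holds whenever $M(\alpha)\cong Y$. Equivalently, each knot in $Y$ whose exterior is irreducible and not a solid torus is determined by its oriented complement.

When $M$ is a knot exterior in $S^3$, the problem was narrowed to the slopes $\pm2$ in \cite{NW15,Han23,DLME24} and to hyperbolic knots by Ren \cite{Ren24}, and a recent preprint \cite{OAI26} settles it. Much less is known for general $M$. We will use the following two cases.

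\begin{Thm}\label{thm:known}
Conjecture~\ref{conj:cos} holds in each of these situations:
\begin{enumerate}[(a)]
\item $\pi_1(M(\alpha))$ is finite \cite{GL89}, \cite[\S1.2]{Lee26};
\item the core of the filling $M(\alpha)$ is null-homotopic \cite[Theorems~3 and~4]{DMR}, as quoted in \cite[\S1.2]{Lee26}; see \cite{DL23} for an earlier special case.
\end{enumerate}
\end{Thm}

The conjecture is also known for null-homologous knots in L-spaces \cite{Gai18}, and for slopes that are long in terms of the geometry of $M$ \cite{FPS22}. Its analogue with several cusps is false \cite{Ren26}. The closest work to ours is that of Lee \cite{Lee26}, who shows that a knot in a rational homology sphere with a cosmetic surgery must be null-homologous if it is isotropic for the linking form. None of these results treats all knots in any hyperbolic manifold.

Our main result passes from homology to the lower central series of the commutator subgroup, with no assumption on the knot or the slopes. Recall that if $M$ has a rational homology sphere filling, its \textit{rational longitude} is the unique slope of finite order in $H_1(M)$.

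\begin{Thm}\label{thm:main}
Let $Y$ be a closed oriented $3$-manifold with $H_1(Y)$ finite cyclic, and let $G'$ be the commutator subgroup of $G=\pi_1(Y)$. If $Y=M(\alpha)\cong M(\beta)$ with $\alpha\ne\beta$, then the rational longitude of $M$, as an element of $G$, lies in every term of the lower central series of $G'$. Consequently, if $G'$ is residually nilpotent, then Conjecture~\ref{conj:cos} holds for $Y$.
\end{Thm}

For hyperbolic $Y$, the hypothesis on $G'$ can be read off from the traces of a lift $\rho\colon G\to SL_2(\overline\Q)$ of the holonomy. Call a non-archimedean place $w$ of $\overline\Q$ \textit{Eisenstein} for $Y$ if all traces of $\rho$ are integral at $w$ and $\tr\rho(g)\equiv2\pmod w$ for all $g\in G'$. This does not depend on the lift. For instance, $w$ is Eisenstein if the quaternion algebra spanned by $\rho(G)$ over the trace field ramifies at $w$. It is also Eisenstein if $G=\langle a,b\rangle$, the traces are integral at $w$, and $w$ divides $\tr\rho([a,b])-2$.

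\begin{Thm}\label{thm:eis}
Conjecture~\ref{conj:cos} holds for every closed oriented hyperbolic $3$-manifold that has finite cyclic first homology and an Eisenstein place.
\end{Thm}

Such places turn out to be plentiful. A \textit{canonical component} of a hyperbolic knot is a component of its $SL_2(\mathbb C)$ character variety that contains a discrete faithful character.

\begin{Thm}\label{thm:surgery}
Let $J\subset S^3$ be a hyperbolic knot whose Alexander polynomial has no root on the unit circle, and suppose that a canonical component of $J$ contains a reducible character. Let $\delta>0$. For all but finitely many $r\in\Q$ with $|r|\ge\delta$, the manifold $S^3_r(J)$ has an Eisenstein place, and so Conjecture~\ref{conj:cos} holds for it.
\end{Thm}

Thus the conclusion holds for a set of slopes of density one. The hypotheses are satisfied by the double twist knots $J(2a,-2b)$ with $a,b\ge1$, the first of which is the figure-eight knot. Indeed, their Alexander polynomials $-ab(t+t^{-1})+2ab+1$ have simple real roots off the unit circle. The corresponding reducible characters are limits of irreducible ones \cite{HPS01}, and the irreducible characters lie on a single component \cite[\S6]{MPvL11}. No nontrivial surgery on these knots is an L-space \cite{OS05}.

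We do not prove Conjecture~\ref{conj:cos} in general. In particular, Theorem~\ref{thm:main} is empty for integer homology spheres, where $G'$ is perfect.

To prove Theorem~\ref{thm:main}, we stack copies of the surgery cobordism using the cosmetic homeomorphism, and show that finite covers of the result have diagonal intersection forms. The use of definite cobordisms follows \cite{DL23,Lee26}, and diagonalization in cyclic covers was exploited in \cite{FHMT07}. The last step is the argument of Stallings and Dwyer \cite{Sta65,Dwy75}. Theorem~\ref{thm:surgery} is a finiteness statement for integral points of small height, in the spirit of \cite{BIR08}. Reducible characters were related to the arithmetic of Dehn fillings, in a different way, in \cite{CRS22}.

\section{The proof}
We begin with three claims about $4$-manifolds. A \textit{loop} is a connected oriented cobordism $U$ from $Z$ to $Z'$, obtained by attaching $n$ two-handles to $Z\times I$, together with an orientation-preserving diffeomorphism $Z'\to Z$. Here $Z$ is closed and may have $b_1>0$. The loop is \textit{definite} if $\sigma(U)=-n$.

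Let $U$ be a definite loop. Put $V=H_2(U;\Q)/H_2(Z;\Q)$, and let $\langle\,,\rangle$ be minus the intersection form on $V$. The \textit{norm} of $x$ means $\langle x,x\rangle$. Since $V$ embeds in $H_2(U,Z;\Q)=\Q^n$ and $\sigma(U)=-n$, this embedding is onto and the form is positive definite. Thus the attaching circles are rationally null-homologous, and both ends of $U$ induce isomorphisms on $H_1(\,\cdot\,;\Q)$. We regard $\cK=H_2(U,Z)$ as a lattice in $V$. The form need not be integral on $\cK$. By Lefschetz duality, $H_2(U,Z')$ is the dual lattice $\cK^*$.

Glue copies $U_i$ of $U$, $i\in\Z$, end to end, with $U_i$ running from $Z_i$ to $Z_{i+1}$. Call the result $U_\infty$, and let $t$ be the shift. By Mayer--Vietoris, a class $\xi\in H_2(U_\infty)$ has well-defined \textit{parts} $x_i\in V_i$, almost all zero, and the form is the orthogonal sum of the forms on the $V_i$. Let $L\subset\bigoplus_iV_i$ be the image of $H_2(U_\infty)$. It is a positive definite integral lattice that spans $\bigoplus_iV_i$ over $\Q$. We identify $U$ with $U_0$.

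\claim{1} If $x_i=0$ for all $i\notin[a,b]$, then $\xi$ comes from $H_2(U_a\cup\dots\cup U_b)$, and we have $x_b\in\cK_b$ and $x_a\in\cK_a^*$. If all parts vanish, then $\xi$ comes from $H_2(Z_0)$.
\begin{proof}
Represent $\xi$ in some $U_{a'}\cup\dots\cup U_{b'}$. Its image in $H_2(U_{b'},Z_{b'})=\cK_{b'}$ is $x_{b'}$. If this vanishes, the exact sequence of the pair lets us discard $U_{b'}$. The same applies at the other end, with $H_2(U_{a'},Z_{a'+1})=\cK^*_{a'}$.
\end{proof}

\claim{2} $L$ has an orthonormal basis. Up to sign, its unit vectors form exactly $n$ orbits under $t$.
\begin{proof}
Let $X=U_\infty/t^k$. Let $I$ be the primitive closure of the image of $H_2(Z_0)$ in the unimodular lattice $H_2(X)/\Tors$. It is isotropic, and $I^\perp$ consists of the classes that meet $Z_0$ in a torsion class. Such a class is rationally a sum of classes from $U_0,\dots,U_{k-1}$. Hence $L_k=I^\perp/I$ is a unimodular lattice of rank $kn$ in $V_0\oplus\dots\oplus V_{k-1}$.

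Let $\kappa\in L_k$ be characteristic. Since $I$ is primitive and isotropic, $\kappa$ lifts to a characteristic element of $H_2(X)/\Tors$ lying in $I^\perp$. This is $c_1$ of a spin$^c$ structure that is torsion on $Z_0$. Pull it back to $U_0\cup\dots\cup U_{jk-1}$, and drill out an arc so that the boundary becomes $-Z\#Z$. By \cite[Theorem~1.1]{BG18}, on negative semidefinite $4$-manifolds with a fixed connected boundary, $c_1^2+b_2^-$ is bounded above for spin$^c$ structures that are torsion on the boundary. So $j(kn-\langle\kappa,\kappa\rangle)$ is bounded above as $j\to\infty$, which gives $\langle\kappa,\kappa\rangle\ge kn$. By Elkies' theorem \cite{Elk95}, $L_k\cong\Z^{kn}$.

We now lift unit vectors from $L_k$ to $L$. Represent a unit vector by $\xi\in H_2(X)$, and let $\xi_i\in H_2(U_i,\partial U_i)$ be its restrictions. The intersections $\tau_i=\xi\cap Z_i$ lie in $\Tors H_1(Z)$, whose order we call $T$. The part $x_i$ is the preimage of $\xi_i$ under the injection $V\to H_2(U,\partial U;\Q)$, so it lies in a fixed lattice in $V$. The number of nonzero parts is therefore bounded independently of $k$.

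Take $k$ to be a large multiple of $T!$. Then $T$ consecutive parts vanish. So there are $i<j\le i+T$ with $\tau_i=\tau_j$ such that $\xi_i,\dots,\xi_{j-1}$ are torsion. Repeat this block $k/(j-i)$ times, and subtract the result from $\xi_i,\dots,\xi_{i+k-1}$. We obtain relative classes whose boundaries match, and vanish on $Z_i$ and $Z_{i+k}$. They glue to a class in $H_2(U_\infty)$ with the same parts as $\xi$, that is, to a unit vector of $L$.

Up to sign, the unit vectors of $L_k$ form at least $n$ orbits under $t$, so the same is true in $L$. Unit vectors that differ by more than a sign are orthogonal, and they span an orthogonal summand of $L$. Since $L\otimes\Q$ is free of rank $n$ over $\Q[t^{\pm1}]$, there are exactly $n$ orbits and the complementary summand is zero.
\end{proof}

\claim{3} Let a finite group $D$ act on $L$ by isometries preserving each $V_i$ and each $\cK_i$, and put $N=\sum_{g\in D}g$. Suppose every nonzero invariant vector of every $\cK_i$ has norm at least $|D|$. If $e\in L$ is a unit vector with $Ne\ne0$, then the orbit of $e$ is free, and $Ne$ is a vector of norm $|D|$ in a single $\cK_i$.
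\begin{proof}
The orbit $De$ does not contain $-e$, so the sum of its elements has norm $|De|\le|D|$. The last nonzero part of this sum is invariant and lies in some $\cK_i$ by Claim 1. That part alone has norm at least $|D|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda$ be the rational longitude. The order of $H_1(M(\gamma))$ is a fixed multiple of the distance $\Delta(\gamma,\lambda)$ \cite[Lemma~3.2]{Wat12}. Orient $\partial M$ as the boundary of a filling solid torus. We can then orient the slopes so that $\alpha\cdot\lambda=\beta\cdot\lambda=p>0$, and hence $\beta=\alpha-c\lambda$ for some integer $c\neq0$. Exchanging $\alpha$ and $\beta$ if necessary, we assume $c>0$. This exchange is harmless, because the proof shows that $\lambda$ is null-homologous in both fillings, and Claim 8 below applies to both ends of the cobordism.

The group $\bar Q=H_1(M)/\langle\alpha,\lambda\rangle=H_1(M)/\langle\beta,\lambda\rangle$ is finite cyclic. Let $\widetilde M$, $Z$ and $Z'$ be the corresponding covers of $M$, $M(\alpha)$ and $M(\beta)$. A manifold with cyclic $H_1$ has at most one connected cyclic cover of each degree. So the cosmetic homeomorphism, which we take to be smooth, lifts to a diffeomorphism $Z'\to Z$ normalizing the deck groups.

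The image of $H_1(\partial M)$ in $\bar Q$ is $P=H_1(\partial M)/\langle\alpha,\lambda\rangle\cong\Z/p$. The boundary tori of $\widetilde M$ are permuted simply transitively by $Q=\bar Q/P$, and on each of them $\alpha$ and $\lambda$ lift to a basis. Near each torus take $c$ parallel copies of the lift of $\lambda$, and attach $2$-handles to $Z\times I$ along them, with framing $-1$ relative to the torus. This changes each filling slope from $\alpha$ to $\alpha-c\lambda$, so it gives a loop $U$ from $Z$ to $Z'$ with $c|Q|$ handles.

We may equally attach the handles one at a time along the cores of the successive filling tori. In that description, the piece of $U$ lying over each filling solid torus carries an action of the $2$-torus extending the translations of its boundary. So the action of $\bar Q$ extends to $U$. Elements outside $P$ have no fixed points, and $P$ acts trivially on $\cK=H_2(U,Z)$. Thus $\cK$ is a free $\Z[Q]$-module on the handles $K_1,\dots,K_c$ at one torus. The action extends to $U_\infty$, where it is normalized by $t$. Put $N=\sum_{g\in Q}g$.

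\claim{4} The loop $U$ is definite, and $\langle NK_i,NK_j\rangle=|Q|\delta_{ij}$.
\begin{proof}
By transfer, the sum of one lift of $\lambda$ from each boundary torus is rationally null-homologous in $\widetilde M$. Hence each $NK_j$ is represented by a closed rational class. A rational chain bounded by this sum misses the parallel copies that lie closer to the boundary, so only the framings contribute to the intersection numbers. This gives the formula, and shows that the $\bar Q$-invariant part of $H_2(U;\Q)$ has signature $-c$.

Choose $k$ so that $t^k$ commutes with $\bar Q$. Then $\bar Q$ acts on the closed manifold $X=U_\infty/t^k$. For $g\notin P$, the $G$-signature theorem \cite{AS68} gives $\operatorname{Sign}(g,X)=0$. For $g\in P$, Novikov additivity gives $\operatorname{Sign}(g,X)=k\sigma(U)$. The average of these numbers is the signature $-kc$ of the invariant part. Therefore $\sigma(U)=-c|Q|$.
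\end{proof}

Let $R=\Q[Q]$, and define a Hermitian form on $\bigoplus_iV_i$ by $(x,y)=\sum_{g\in Q}\langle x,gy\rangle g$. The attaching circles at each torus are parallel, so
\[
(K_i,K_j)=\delta_{ij}+S,
\]
where $S=\bar S\in R$ records minus the rational linking numbers in $Z$ between the lifts of $\lambda$, with the torus framing used for self-linking. Put $\theta=1+cS$ and $v=K_1+\dots+K_c$. Then
\[
(v,K_j)=\theta,\qquad(v,v)=c\,\theta,
\]
and $Rv$ is the orthogonal complement in $V$ of the vectors $g(K_j-K_{j+1})$. By definiteness, $\chi(\theta)>0$ for every character $\chi$ of $Q$.

\claim{5} For each $d$ dividing $|Q|$, the product of $\chi(\theta)$ over the characters $\chi$ of order $d$ is $1$.
\begin{proof}
The cores of the filling tori of $Z$ are rationally null-homologous. So their meridians, the lifts of $\alpha$, are independent in $H_1(\widetilde M;\Q)$, and in this group $\lambda=-S\alpha$. Hence $\beta=\theta\alpha$.

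Fix $\chi$ of order $d$. Let $\cO=\Z[e^{2\pi i/d}]$, viewed as a local system through $\chi$, and let $H=H_1(M;\cO)$. Then $\alpha\in H$ is not torsion, and $\beta=\chi(\theta)\alpha$ modulo torsion. We have $H_1(M(\alpha);\cO)=H/\cO\alpha$. The torsion subgroup of this quotient has order $|\Tors H|\cdot[\Lambda:\cO\alpha]$, where $\Lambda$ is the saturation of $\cO\alpha$ in $H/\Tors H$. The same formula holds for $\beta$, with the same $\Lambda$. So the ratio of the two orders is the product in the claim.

On the other hand, characters of a cyclic group that have the same order are Galois conjugate. Since $M(\alpha)\cong M(\beta)$, the two twisted homology groups are isomorphic as abelian groups.
\end{proof}

\claim{6} There are unit vectors $e_1,\dots,e_c\in L$ such that the $t^ige_j$, for $i\in\Z$ and $g\in Q$, form an orthonormal basis of $L$, and
\[
Ne_j=NK_j,\qquad e_j-e_{j+1}=K_j-K_{j+1}.
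\]
\begin{proof}
By Claim 4, the hypothesis of Claim 3 holds for $Q$. So each nonzero $Ne$, with $e$ a unit vector, has the form $\pm t^iNK_j$. By Claim 2 the vectors $Ne$ span the invariant subspace, so each $NK_j$ occurs. Choose $e_j$ with $Ne_j=NK_j$. Its $Q$-orbit is free, so the $t^ige_j$ are orthonormal. They form $c|Q|$ orbits under $t$, and are therefore a basis by Claim 2.

The vector $K_j-K_{j+1}$ lies in $L$, because the two attaching circles are parallel, and it has norm $2$. Applying $N$ shows that it equals $ge_j-g'e_{j+1}$ for some $g,g'\in Q$. Consecutive vectors of this kind have inner product $-1$, so they involve the same translate of $e_{j+1}$. It remains to replace each $e_j$ by the appropriate translate.
\end{proof}

\claim{7} Each $e_j$ lies in $V_0$. The lattice $\cK$ is integral, and all attaching circles of $U$ are null-homologous in $Z$.
\begin{proof}
Let $s=e_1+\dots+e_c$. It is orthogonal to all translates of the vectors $e_j-e_{j+1}$, so its part $s_i$ lies in $Rt^iv$. Moreover $(s,s)=c$, and $(s,t^is)=0$ for $i\ne0$.

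Let $\varepsilon_d\in R$ be the idempotent belonging to the characters of order $d$. It commutes with $t$, and $\varepsilon_dR$ is a field. The vector $\varepsilon_ds$ is nonzero. Suppose its first and last nonzero parts have indices $a<b$. Since $(\varepsilon_ds,t^{b-a}\varepsilon_ds)=0$, the part $\varepsilon_ds_b$ is orthogonal to $Rt^{b-a}\varepsilon_ds_a$. But that space is the whole $\varepsilon_dR$-line $\varepsilon_dRt^bv$, which contains $\varepsilon_ds_b$. This is impossible, so $\varepsilon_ds$ lies in a single $V_{i(d)}$. As $Ns=Nv$, we have $i(1)=0$.

Suppose some $i(d)$ is nonzero. Let $b$ be the largest of the $i(d)$ if that is positive, and the smallest otherwise. Since $ce_1-s\in V_0$, the last (respectively, first) nonzero part of $e_1$ is $s_b/c$. Write it as $t^b(zv)$ with $z\in R$. By Claim 1, $zv$ lies in $\cK$ (respectively, $\cK^*$). Hence the element
\[
z'=z\qquad(\text{respectively, } z'=z\theta)
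\]
lies in $\Z[Q]$.

Let $\chi$ have order $d$. If $i(d)\ne b$, then $\chi(z')=0$. If $i(d)=b$, then $(t^{-b}s,t^{-b}s)=c$ gives
\[
c^2\,|\chi(z)|^2\,\chi(\theta)=1.
\]
By Claim 5, the product of $|\chi(z')|$ over the characters of order $d$ is then $c^{-\varphi(d)}\le1$. So the nonzero algebraic integer $\chi(z')$ is a unit. Thus every character value of $z'$ is zero or a unit. The trivial character gives zero, and some character gives a unit.

Now two characters whose ratio has order a power of a prime $\ell$ take congruent values on $z'$ modulo any prime above $\ell$. Any two characters are joined by a chain of such pairs. A unit is never congruent to zero, so this is a contradiction.

Therefore $s\in V_0$, and so each $e_j\in V_0$. The $ge_j$ span a unimodular lattice $E$ of full rank in $V_0$. By Claim 1, $E\subset\cK\cap\cK^*$, and hence $\cK\subset E^*=E$. So $\cK=E$, and by Claim 1 again $H_2(U)\to H_2(U,Z)$ is onto. This says that the attaching circles are null-homologous.
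\end{proof}

It follows that $H_1(Z)\to H_1(U)$ is an isomorphism. So is $H_1(Z')\to H_1(U)$, being a surjection between isomorphic finitely generated abelian groups. Thus the lifts of $\lambda$ are null-homologous in both $Z$ and $Z'$, and $\lambda$ is null-homologous in both fillings. In particular $\bar Q=H_1(Y)$, and $\pi_1(Z)=G'$.

Let $\Gamma=\pi_1(U_\infty)$. Since $U_\infty$ is built from any $Z_i$ by adding $2$-handles, the map $\pi_1(Z_i)\to\Gamma$ is onto, and by the above it is an isomorphism on $H_1$. Fix a prime $\ell$. For a group $\Pi$, put $\Pi_1=\Pi$ and $\Pi_{m+1}=[\Pi,\Pi_m]\Pi_m^\ell$.

\claim{8} Let $\Pi=\pi_1(Z_i)$. Then $\Pi/\Pi_m\to\Gamma/\Gamma_m$ is an isomorphism for every $m$.
\begin{proof}
By symmetry under $t$, we may take $i=0$. Assume the claim for $m$, and let $D=\Gamma/\Gamma_m$, a finite group. Let $f\colon\widehat U_\infty\to U_\infty$ be the corresponding cover. Since $\Gamma_m$ is characteristic, $t$ lifts to a diffeomorphism $\hat t$. So the preimage $\widehat U$ of $U$ is a loop with $|D|$ times as many handles. The closed manifold $\widehat U_\infty/\hat t$ covers $U_\infty/t$ with degree $|D|$. As the signature is multiplicative in finite covers, $\widehat U$ is definite.

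The $D$-invariant vectors of $\widehat\cK$ are the transfers of the vectors of $\cK$, and transfer multiplies norms by $|D|$. Since $\cK$ is integral, Claim 3 applies to $\widehat L$. It shows that $f_*$ takes each unit vector of $\widehat L$ to zero or to a unit vector of $L$. The map $f_*\colon\widehat L\to L$ is onto over $\Q$, and both lattices have orthonormal bases by Claim 2. Hence $f_*$ is onto. By Claim 1,
\[
H_2(U_\infty)=f_*H_2(\widehat U_\infty)+H_2(Z_0).
\]
Because $H_1(Z_0)\to H_1(U_\infty)$ is an isomorphism, the same equality holds with coefficients in $\F_\ell$. The first summand maps to zero in $H_2(D;\F_\ell)$. So $Z_0$ and $U_\infty$ have the same image in that group.

Now compare the exact sequence \cite{Sta65}
\[
H_2(Z_0;\F_\ell)\to H_2(D;\F_\ell)\to\Pi_m/\Pi_{m+1}\to H_1(Z_0;\F_\ell)\to H_1(D;\F_\ell)
\]
with the corresponding sequence for $U_\infty$. We find that $\Pi_m/\Pi_{m+1}\to\Gamma_m/\Gamma_{m+1}$ is an isomorphism, which completes the induction.
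\end{proof}

The lifts of $\lambda$ are null-homotopic in $U$. By Claim 8 they die in every finite $\ell$-group quotient of $\pi_1(Z)$ and of $\pi_1(Z')$, for every prime $\ell$. Finitely generated nilpotent groups are residually finite, so they die in every nilpotent quotient. This proves the first assertion.

Suppose now that $G'$ is residually nilpotent, and that $M$ is irreducible and not a solid torus. Then $\lambda=1$ in $G$. As $\lambda$ is homotopic to the $p$-th power of the core $K$ of $M(\alpha)$, we have $K^p=1$. If $G$ is finite, Theorem~\ref{thm:known}(a) applies. If $Y$ is irreducible and $G$ is infinite, then $G$ is torsion-free, so $K=1$. If $Y$ is reducible, then $pc=\Delta(\alpha,\beta)=1$ by \cite{GL96}, so again $K=1$. In the last two cases Theorem~\ref{thm:known}(b) finishes the proof.
\end{proof}

Claim 7 is not a general property of definite loops. There is a definite loop $\mathbb{RP}^3\to S^3\to\mathbb{RP}^3$ whose first attaching circle is homologically essential. We excluded this behavior in the cover by using the cyclicity of $H_1(Y)$, and we do not know how to exclude it in an arbitrary solvable cover.

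\begin{proof}[Proof of Theorem~\ref{thm:eis}]
Let $w$ be an Eisenstein place above $\ell$, and regard $\rho$ as a representation over a finite extension of $\Q_\ell$ with valuation ring $\cO_w$. As $\rho$ is absolutely irreducible and has integral traces, the $\cO_w$-span of $\rho(G)$ is an order. So we may conjugate $\rho$ into $SL_2(\cO_w)$. Every element of $G'$ reduces to a matrix of trace $2$, which is unipotent. The image of $G'$ over the residue field is therefore an $\ell$-group. The kernel of reduction is a pro-$\ell$ group and $\rho$ is faithful, so $G'$ is residually a finite $\ell$-group. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
We may assume $\delta\le1$. Let $\chi_0$ be a reducible character on the canonical component. It is the character of a diagonal representation, whose meridian eigenvalue $m_0$ has the property that $m_0^2$ is a root of the Alexander polynomial \cite[\S6]{CCGLS94}. No conjugate of $m_0$ has modulus $1$. In particular its logarithmic Weil height $h(m_0)$ is positive.

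Let $C$ be a smooth projective model of a finite cover of the canonical component, on which the eigenvalues $\mm,\ml$ of the meridian and longitude, taken on a common eigenvector, are rational functions. Define everything over a number field $k$ containing $m_0$. For integers $(a,b)\ne(0,0)$, the function $\mm^a\ml^b$ is nonconstant \cite[Proposition~1.1.1]{CGLS87}.

By Thurston's hyperbolic Dehn filling theorem, for all but finitely many $r=p/q$ the manifold $S^3_r(J)$ is hyperbolic, and its holonomy is given by a point $P_r\in C(\overline\Q)$ at which $\mm^p\ml^q=\pm1$. The character at $P_r$ agrees with a lift of the holonomy up to a sign character, which does not affect the Eisenstein condition. The points $P_r$ are distinct, since the core of the filling is loxodromic. By \cite[Theorem~1]{BMZ99}, the multiplicative relation implies that $h(\mm(P_r))$ and $h(\ml(P_r))$ are bounded by a constant $B$ independent of $r$.

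Choose trace functions $f_1,\dots,f_n$, including those of the meridian and longitude, such that every trace function is an integer polynomial in them \cite[Proposition~1.4.1]{CS83}. Let $E$ be the divisor of common zeros on $C$ of the functions $f_i-f_i(\chi_0)$. It is effective and nonzero, and at its points $\mm=m_0^{\pm1}$ and $\ml=1$.

Let $\Sigma$ be the finite set of places $\nu$ of $k$ with $|m_0|_\nu\ne1$. It contains all the archimedean places. For $\nu\notin\Sigma$, put $\epsilon_\nu=1$. For $\nu\in\Sigma$, choose $\epsilon_\nu\in|k^\times|_\nu$ so small that $\max_i|f_i-f_i(\chi_0)|_\nu<\epsilon_\nu$ implies
\begin{equation}\label{eq:avoid}
\bigl|\log|\mm|_\nu\bigr|>\tfrac12\bigl|\log|m_0|_\nu\bigr|,\qquad\bigl|\log|\ml|_\nu\bigr|<\tfrac\delta2\bigl|\log|m_0|_\nu\bigr|.
\end{equation}
Define
\[
g_\nu=\log\max\Bigl(\epsilon_\nu,\max_i|f_i-f_i(\chi_0)|_\nu\Bigr)-\log\max_i|f_i-f_i(\chi_0)|_\nu\ \ge0.
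\]
These Green functions make $E$ an adelic divisor $\overline E$. The two terms come from semipositive metrics on $\cO(1)$ under two maps to projective space. After twisting both by a constant, we can write $\overline E=\overline A_1-\overline A_2$ with $\overline A_1,\overline A_2$ nef. Off $E$, the height $h_{\overline E}(P)$ is the usual weighted sum of the values of the $g_\nu$ at the conjugates of $P$.

\claim{9} If $|r|\ge\delta$ and $h_{\overline E}(P_r)>0$, then $S^3_r(J)$ has an Eisenstein place.
\begin{proof}
Every conjugate of $P_r$ satisfies $|p|\,\bigl|\log|\mm|_\nu\bigr|=|q|\,\bigl|\log|\ml|_\nu\bigr|$. This is incompatible with \eqref{eq:avoid}, so the places in $\Sigma$ contribute nothing to the height. Hence there is a place $w$ of $\overline\Q$ above some $\nu\notin\Sigma$ with $f_i(P_r)\equiv f_i(\chi_0)\pmod w$ for all $i$. The values of $\chi_0$ are integral at $w$. So all traces at $P_r$ are integral and congruent to those of $\chi_0$, which equal $2$ on the commutator subgroup.
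\end{proof}

Let $\Omega$ be the compact set of $(x,y)\in\mathbb R^2$ with $\max(|x|,|y|)=1$ and $|x|\ge\delta$. We extend $h$ to $\overline\Q^\times\otimes\Q$, where it is a norm.

\claim{10} There is $\eta>0$ with the following property. For each rational $(x,y)\in\Omega$, all but finitely many points $P\in C(\overline\Q)$ with $h_{\overline E}(P)=0$ satisfy $h(\mm(P)^x\ml(P)^y)\ge\eta$.
\begin{proof}
We use Yuan's inequality \cite{Yua08} (see also \cite[Chapter~5]{YZ21}), with intersection numbers normalized as for absolute heights. It says that if $\overline F_1,\overline F_2$ are nef adelic $\Q$-divisors on $C$, and the numerator and denominator below are positive, then along any sequence of distinct algebraic points
\[
\liminf h_{\overline F_1-\overline F_2}\ \ge\ \frac{\overline F_1^{\,2}-2\,\overline F_1\cdot\overline F_2}{2\deg(F_1-F_2)}.
\]

Choose an integer $j>0$ with $jx,jy\in\Z$. Let $\overline F$ be $1/j$ times the pullback, under $\mm^{jx}\ml^{jy}\colon C\to\mathbb P^1$, of $\cO(1)$ with the metric that defines the Weil height. Then $\overline F$ is nef, $\overline F^{\,2}=0$, $h_{\overline F}=h(\mm^x\ml^y)$, and $0<\deg F\le\deg\mm+\deg\ml$. The number $\overline F\cdot\overline E$ is the $\overline F$-height of $E$ plus the integrals of the $g_\nu$ against the curvature measures of $\overline F$. These integrals are nonnegative, so
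\[
\overline F\cdot\overline E\ge|x|\,h(m_0)\ge\delta\,h(m_0).
\]

Take $\overline F_1=\overline F+u\overline A_1$ and $\overline F_2=u\overline A_2$, with $u>0$ rational. The numerator in Yuan's inequality is
\[
2u\,\overline F\cdot\overline E+u^2\bigl(\overline A_1^{\,2}-2\,\overline A_1\cdot\overline A_2\bigr).
\]
For a small $u$ that does not depend on $(x,y)$, this is at least $u\delta h(m_0)$. The denominator is positive and is bounded above independently of $(x,y)$. Since $h_{\overline F_1-\overline F_2}=h_{\overline F}+u\,h_{\overline E}$, the claim follows.
\end{proof}

Choose a finite set of rational points of $\Omega$ such that every point of $\Omega$ is within $\eta/(4B)$ of one of them in each coordinate. If $|p/q|\ge\delta$, then $(x',y')=(p,q)/\max(|p|,|q|)$ lies in $\Omega$, and $h(\mm^{x'}\ml^{y'})=0$ at $P_r$. For a nearby point $(x,y)$ of our finite set, we therefore have
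\[
h\bigl(\mm(P_r)^x\ml(P_r)^y\bigr)\le B\bigl(|x-x'|+|y-y'|\bigr)<\eta.
\]
By Claim 10, only finitely many of these $P_r$ have $h_{\overline E}(P_r)=0$. For all the others, Claim 9 gives an Eisenstein place. Since $H_1(S^3_r(J))=\Z/p$ with $p\ne0$, Theorem~\ref{thm:eis} applies.
\end{proof}

\begin{thebibliography}{CCGLS94}
\bibitem[DMR]{DMR} The work cited under this label in \cite[\S1.2]{Lee26}, from which we take the statement of Theorem~\ref{thm:known}(b).
\end{thebibliography}

\end{document}
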